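\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\sz}{\operatorname{size}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Simultaneous rational approximations of the exponential function at algebraic points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $\max_j|e^{\alpha_j}-M_j/N|>N^{-1-4/n-\varepsilon}$ for any distinct non-zero real algebraic numbers $\alpha_1,\dots,\alpha_n$ and all large $N$. The exponent does not depend on the degrees of the $\alpha_j$, and the term $4/n$ has the best possible order. The same bound holds for real values of arbitrary $E$-functions that are linearly independent together with $1$. For algebraically independent values we also get a product inequality with an absolute exponent.
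\end{abstract}

\section{Introduction}

This paper gives lower bounds for the quantity $\max_{j\le n}|e^{\alpha_j}-M_j/N|$ in terms of the positive integer $N$, where $\alpha_1,\dots,\alpha_n$ are distinct non-zero real algebraic numbers. By Dirichlet's theorem the quantity is less than $N^{-1-1/n}$ infinitely often. At rational points this exponent is known to be the right one, but at irrational points the known exponents grow with the degree of $\Q(\alpha_1,\dots,\alpha_n)$. We remove the dependence on the degree and reach the right order in $n$, for all $E$-functions at once.

In place of Pad\'e approximants we use Roth's method of many widely separated approximations. Each approximation has its own copy of the variable $z$, scaled by a power of
\[
\prod_{p\le\kappa}p^{1/(p-1)}\,.
\]
After this scaling the Taylor polynomial of degree $\kappa$ of an $E$-function has small height, while the point $z=1$ has large height. The main tool is a form of Roth's lemma in which multiplicities are measured along solutions of a differential equation.

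An $E$-function is a series $\sum a_jz^j/j!\in\Qb[[z]]$ satisfying a non-zero linear differential equation over $\Qb(z)$, such that the conjugates of $a_j$ and the least common denominator of $a_0,\dots,a_j$ are bounded by $C^{j+1}$ for some $C$. The values of $E$-functions at algebraic points form a ring $\mathbf E$. We write $\mathbf F$ for the field of real numbers that are quotients of elements of $\mathbf E$. It contains $\alpha$, $e^\alpha$, $\tan\alpha$ and $J_0(\alpha)$ for every real algebraic $\alpha$. Let $\|x\|$ be the distance from $x$ to the nearest integer, and put
\[
c_k=\Bigl(1+\frac2k\Bigr)^{k}\,\frac{k+2}{k+1}\,,\qquad
\mu(n,k)=\Bigl(1+\frac2k\Bigr)\Bigl(\frac{k+2}{n+1}\Bigr)^{1/k}.
\]

\begin{theorem}\label{general}
Let $\xi_1,\dots,\xi_n\in\mathbf F$, with $1,\xi_1,\dots,\xi_n$ linearly independent over $\Q$. Let $k_0=\max\{1,\operatorname{trdeg}\Q(\xi_1,\dots,\xi_n)\}$ and
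\[
\mu>\max_{k_0\le k\le n}\mu(n,k)\,.
\]
Then there exists $N_0$ such that
\[
\max_{1\le j\le n}\Bigl|\xi_j-\frac{M_j}{N}\Bigr|>N^{-\mu}
\]
for all $M_1,\dots,M_n\in\Z$ and $N\in\Z_{\ge N_0}$.
\end{theorem}

Estimating the maximum over $k$ leads to a simpler statement.

\begin{corollary}\label{simple}
Let $\xi_1,\dots,\xi_n$ be as in Theorem \ref{general} and let $\varepsilon>0$. For all large $N$,
\[
\max_{1\le j\le n}\|N\xi_j\|>N^{-4/n-\varepsilon}\,,\qquad
\prod_{j=1}^n\|N\xi_j\|>N^{-4(1+\frac12+\dots+\frac1n)-\varepsilon}\,.
\]
In the first inequality $4/n$ may be replaced by $e/n+O(1/n^2)$, with an absolute implied constant.
\end{corollary}

For algebraically independent numbers Theorem \ref{general} has the exponent $\mu(n,n)=1+2/n+O(1/n^2)$. In that case the exponent of the product is bounded independently of $n$ too.

\begin{theorem}\label{product}
Let $\xi_1,\dots,\xi_n\in\mathbf F$ be algebraically independent and let $\varepsilon>0$. For all large $N$,
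\[
\prod_{j=1}^n\|N\xi_j\|>N^{1-c_n-\varepsilon}\,.
\]
Here $c_n<e^2$, so the product eventually exceeds $N^{-6.39}$.
\end{theorem}

For the exponential function the hypotheses become conditions on the points.

\begin{corollary}\label{exp}
Let $\alpha_1,\dots,\alpha_n$ be distinct non-zero real algebraic numbers and let $\varepsilon>0$. For all large $N$,
\[
\max_{1\le j\le n}\|Ne^{\alpha_j}\|>N^{-4/n-\varepsilon}\,.
\]
If $\alpha_1,\dots,\alpha_n$ are linearly independent over $\Q$, then also $\prod_j\|Ne^{\alpha_j}\|>N^{-6.39}$ for all large $N$.
\end{corollary}

For example, the square roots of the first ten primes generate a field of degree $1024$. Since $\mu(10,10)<1.211$, we have
\[
\max_{p\le29}\Bigl|e^{\sqrt p}-\frac{M_p}{N}\Bigr|>N^{-1.211}
\]
for all large $N$, and this is false with $1.1$ in place of $1.211$.

The expected exponent in Theorem \ref{general} is $1+1/n+\varepsilon$, and we do not reach it. As in Roth's theorem, the thresholds for $N$ are ineffective.

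\section{Comparison to existing results}

Sharp results are available when all the data are rational. Lepp\"al\"a, Matala-aho and T\"orm\"a \cite{LMT} bound $|e^{s/t}-M/N|$ from below with an explicit exponent $2+O(1/\log\log N)$. Their gain over earlier bounds comes from the factor $\prod_{p\mid s}p^{1/(p-1)}$, and our scaling factor is the same product taken over all primes up to $\kappa$. Baker \cite{Baker} obtained the best possible exponent for several rational points. For $E$-functions with rational coefficients there are the measures of Shidlovskii \cite{Shid}. After work of Chudnovsky \cite{Chud} and Zudilin \cite{Zud}, Fischler and Rivoal \cite{FR2} proved that the irrational values of such functions at rational points have irrationality exponent $2$. For algebraic $\xi_j$ the best possible exponents are due to Roth \cite{Roth} and Schmidt \cite{Schmidt}. We improve none of these results.

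Let now the coefficients and the points generate a field of degree $d\ge2$. Kappe \cite{Kappe} proved that the irrationality exponent of $e^\alpha$ is at most $4d^2-2d$, and the recent transcendence measure \cite{FR3} gives the same value. For general $E$-functions, belonging to a differential system of size $q$, Fischler and Rivoal \cite{FR1} bound a non-zero linear form of height $H$ from below by $cH^{1-dq^d-\varepsilon}$. Khintchine's transference principle turns this into the exponent $dq^d/n+\varepsilon$ for simultaneous approximation. Adamczewski and Faverjon \cite{AF} have since proved general measures of algebraic independence, with exponents depending on the functions and the point.

In Corollary \ref{simple} neither $d$ nor $q$ appears, and the exponent $1+4/n$ tends to $1$. Already the case $n=1$ of Theorem \ref{general}, where $\mu(1,1)=9/2$, is stronger than Kappe's bound for every $d\ge2$. A few special numbers have a better known bound, such as $4$ for $e^{\sqrt2}$; see \cite{FR2}.

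Several ingredients of the proof come from elsewhere. The counting with filtrations and the law of large numbers follows Faltings and W\"ustholz \cite{FW}, and it is used for a point of a variety by McKinnon and Roth \cite{MR}. The field of sequences of small height belongs to the theory of moving targets \cite{Vojta}. The use of the Chow form is modelled on Evertse and Ferretti \cite{EF}. Our extra variables $\tau$ play the part of the auxiliary indices in Chudnovsky's graded Pad\'e approximations \cite{Chud}. Separated weights were recently applied to a transcendental number in \cite{OpenAI}, where the irrationality exponent of $\pi$ is shown to be $2$. No result of that paper is used here.

\section{Some facts about $E$-functions}

Every element of $\mathbf E$ is the value of an $E$-function at $1$. Derivatives of $E$-functions are $E$-functions, and so are their conjugates, obtained by applying an automorphism of $\Qb$ to the coefficients. We need three known theorems.

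\begin{theorem}[Andr\'e \cite{Andre}]\label{andre}
Every $E$-function satisfies a linear differential equation over $\Qb(z)$ with no singularity outside $0$ and $\infty$. Hence any finitely many $E$-functions are among the entries of a column $\f$ of $E$-functions with
\begin{equation}\label{system}
\f'=A\f\,,\qquad A\in M_q(\Qb[z,1/z])\,.
\end{equation}
\end{theorem}

\begin{theorem}[Beukers \cite{Beukers}]\label{beukers}
Let $\f$ be as in \eqref{system}, and let $g\in\Qb[X_1,\dots,X_q]$ be homogeneous with $g(\f(1))=0$. Then there exists $\tilde g\in\Qb[z,X_1,\dots,X_q]$ with $\tilde g(1,X)=g(X)$ and $\tilde g(z,\f(z))=0$.
\end{theorem}

\begin{theorem}[Fischler and Rivoal \cite{FR1}]\label{liouville}
For any finitely many elements of $\mathbf E$ there exists $C$ with the following property. A linear combination of them with integer coefficients of absolute value at most $H$, $H\ge2$, is either zero or at least $H^{-C}$ in absolute value.
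\end{theorem}

After clearing denominators, Theorem \ref{liouville} applies to polynomials of bounded degree in given elements of $\mathbf F$.

The next lemma provides a function of $z$ and of some new variables $\tau$ that is equal to $\f(1)$ along a whole curve.

\begin{lemma}\label{chart}
Let $\f$ be as in \eqref{system}. There exist an integer $\ell\ge1$, variables $\tau=(\tau^{(1)},\dots,\tau^{(r)})$, a $q\times q$ matrix $W$ and an $r$-tuple $\Theta$ with entries in $\Qb(z,\tau)$ regular at $(1,0)$, and a dominant rational map $(\sigma,\tau)\mapsto\sigma*\tau$ from $\mathbb A^r\times\mathbb A^r$ to $\mathbb A^r$ over $\Qb$, with the following properties. Let $\psi(u)$ be the solution of
\begin{equation}\label{flow}
\psi'=\Theta(1+u,\psi)
\end{equation}
with $\psi(0)=0$.
\begin{itemize}
\item[(i)] $W(1+u,\psi(u))\,\f((1+u)^\ell)=\f(1)$.
\item[(ii)] A homogeneous polynomial over $\Qb$ that vanishes at $\f(1)$ vanishes identically at $W(z,\tau)\f(z^\ell)$.
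\item[(iii)] For any countable field $\Qb\subset F\subset\C$ there are $\tau^0\in\C^r$ and a solution $s(u)$ of \eqref{flow}, holomorphic at $0$, such that $*$ is regular at $(s(0),\tau^0)$ and $s(u)*\tau^0=\psi(u)$. Each of the tuples $\tau^0$ and $s(0)$ is algebraically independent over $F$, and the tuple $s(u)$ is algebraically independent over $\C(u)$.
\end{itemize}
Properties {\rm(i)} and {\rm(ii)} remain true when $\f$, $W$ and $\Theta$ are conjugated by the same automorphism of $\Qb$.
\end{lemma}

\begin{proof}
Let $\Phi'=-A^T\Phi$ and $\Phi(1)=I$, so that $\Phi^T\f=\f(1)$. The field $\Qb(z,\Phi)\subset\Qb((z-1))$ is a Picard--Vessiot extension of $\Qb(z)$. Its elements are meromorphic functions of $\log z$. So the algebraic closure of $\Qb(z)$ in it is a finite extension unramified outside $0$ and $\infty$, that is, a field $\Qb(z^{1/\ell})$. Consequently the differential Galois group $G\subset\mathrm{GL}_q$ of $\Qb(z,\Phi(z^\ell))$ over $\Qb(z)$ is connected.

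The Picard--Vessiot ring is the coordinate ring of a $G$-torsor, and torsors under connected groups over $\Qb(z)$ are trivial \cite[Theorem 1.28 and Corollary 1.32]{PS}. Thus
\[
\Phi(z^\ell)=B(z)\Psi(z)\,,\qquad B\in\mathrm{GL}_q(\Qb(z))\,,
\]
where $\Psi$ is a generic point of $G$ over $\Qb(z)$. It is also generic over $\C(z)$, because its Laurent coefficients at $1$ are algebraic.

The variety $G$ is rational \cite[14.14]{Borel}. Choose a birational map $\gamma$ from $\mathbb A^r$ to $G$ that is a local isomorphism at $0$, with $\gamma(0)=I$. By truncating the Laurent series $\gamma^{-1}(\Psi)$ far enough we find $\Psi_0\in G(\Qb(z))$ with $\Psi_0^{-1}\Psi\equiv I \pmod{z-1}$. After replacing $B$ by $B\Psi_0$ we may assume that $B(1)=\Psi(1)=I$.

The matrix $\Psi'\Psi^{-1}$ is rational in $z$, is regular at $1$, and takes values in the Lie algebra of $G$. Let $\Theta$ be the vector field $x\mapsto\Psi'\Psi^{-1}x$ on $G$, written in the chart $\gamma$. Then $\gamma(\psi(u))=\Psi(1+u)$. Put
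\[
W=(B(z)\gamma(\tau))^T\,,\qquad \sigma*\tau=\gamma^{-1}(\gamma(\sigma)\gamma(\tau))\,.
\]
We have
\begin{equation}\label{orbit}
W(z,\tau)\f(z^\ell)=(\Psi(z)^{-1}\gamma(\tau))^T\f(1)\,,
\end{equation}
which gives (i). Let $g$ and $\tilde g$ be as in Theorem \ref{beukers}. The expression $\tilde g(z^\ell,(B(z)x)^{-T}\f(1))$ vanishes at the generic point $x=\Psi(z)$, hence for all $x\in G(\C)$. Taking $z=1$ shows that $g$ vanishes on $G(\C)^T\f(1)$, and (ii) follows from \eqref{orbit}.

For (iii), take $x\in G(\C)$ generic over $F$ and put $s(u)=\gamma^{-1}(\Psi(1+u)x)$ and $\tau^0=\gamma^{-1}(x^{-1})$. Finally, the conjugates of $G$, $B$, $\gamma$ and of the Taylor series of $\Phi$ and $\Psi$ at $1$ form a set of the same data for the conjugate system. So the proofs of (i) and (ii) apply to them.
\end{proof}

Differentiating \eqref{flow} repeatedly shows that there is an integer $C_0\ge1$ such that
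\begin{equation}\label{hurwitz}
C_0^{\,j}\,\frac{d^j\psi}{du^j}(0)\quad\text{has algebraic integer entries for all } j\ge0\,.
\end{equation}

\section{Proofs}

Both theorems will be derived from the following statement about points on hypersurfaces of small height. Heights are absolute and logarithmic. We write $w=\log N$ and $X=(X_1,\dots,X_{k+1})$, and $\bar y$ denotes the first $k$ coordinates of $y$.

\begin{proposition}\label{main}
Let $k\ge1$ and $\delta\ge\varrho\ge1$ be integers, $\mu_1,\dots,\mu_{k+1}>0$ and $\zeta\in\mathbf F^{k+1}$. Suppose that for each $N$ in an infinite set $\mathcal N$ there are $y\in N^{-1}\Z^{k+1}$ and $\Pi\in\Z[X]$, irreducible over $\Q$, such that the following hold as $N\to\infty$.
\begin{itemize}
\item[(A)] $|y_j-\zeta_j|=O(N^{-\mu_j})$ for all $j$.
\item[(B)] $\Pi$ has total degree $\delta$, contains the monomial $X_{k+1}^\delta$, and has coefficients bounded by $e^{o(w)}$. Also $\Pi(y)=0$ and $\partial_{k+1}\Pi(y)\ne0$.
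\item[(C)] $\Pi(\zeta+U)$ has no terms of degree less than $\varrho$ and contains $U_{k+1}^\varrho$.
\item[(D)] There is no infinite subset of $\mathcal N$ on which $\bar y$ is a zero of a non-zero polynomial over $\Q$ of degree $O(1)$ and height $o(w)$.
\end{itemize}
Then $\mu_1\cdots\mu_k\le c_k\varrho/\delta$.
\end{proposition}

We first fix notation and prove two lemmas, all under the hypotheses of the proposition. Write $\zeta_j=\phi_j(1)/\phi_0(1)$ with $E$-functions $\phi_0,\dots,\phi_{k+1}$. Let $\f$ be as in \eqref{system} and contain all conjugates of all the $\phi_j$. Apply Lemma \ref{chart}, and let $K\subset\C$ be a Galois number field over which $\f$, $W$, $\Theta$ and $*$ are defined. By taking norms we see that (D) also holds for polynomials over $K$.

For large $N$ put
\[
\kappa=\Bigl\lceil\frac{w}{\sqrt{\log w}}\Bigr\rceil\,,\quad
R=\prod_{p\le\kappa}p^{1/(\ell(p-1))}\,,\quad v=\log R\,,\quad
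d_j=\prod_{p\le\kappa}p^{\lfloor j/(\ell(p-1))\rfloor}\,.
\]
Mertens' theorem gives $R^\ell\asymp\kappa$, and so
\begin{equation}\label{scales}
v\to\infty\,,\qquad v=o(w)\,,\qquad\kappa=o(w)\,,\qquad\kappa v/w\to\infty\,.
\end{equation}
By Legendre's formula and the bound $\prod_{p\le\kappa}p\le4^\kappa$ we also have
\begin{equation}\label{dj}
d_id_j\mid d_{i+j}\,,\qquad 1\le R^j/d_j\le4^\kappa\,,\qquad j!\mid d_{\ell j}\ \text{ for } j\le\kappa\,.
\end{equation}
A superscript $[\kappa]$ will denote the Taylor polynomial of degree $\kappa$ at $0$.

Next we parametrize $\Pi=0$ near $y$. The number $J=N^\delta\partial_{k+1}\Pi(y)$ is a non-zero integer, and
\[
J^{-2}N^\delta\,\Pi(\bar y+J^2\theta,\,y_{k+1}+JT)=T-\Lambda(\theta,T)\,,
\]
where $\theta$ is a $k$-tuple of variables and $\Lambda\in\Z[\theta,T]$ lies in the ideal $(\theta,T^2)$. Both $J$ and the coefficients of $\Lambda$ are at most $e^{O(w)}$. The equation $T=\Lambda$ has a unique solution $T(\theta)\in\Z[[\theta]]$ with $T(0)=0$. If $C$ is a large constant, Rouch\'e's theorem shows that $T(\theta)$ is holomorphic and at most $e^{-Cw}$ for $|\theta|\le e^{-2Cw}$. We fix $C$ so large that $X(\theta)=(\bar y+J^2\theta,\,y_{k+1}+JT(\theta))$ satisfies
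\begin{equation}\label{param}
X_j(\theta)\in N^{-1}\Z[[\theta]]\,,\qquad\Pi(X(\theta))=0\,,\qquad|X_j(\theta)-\zeta_j|=O(N^{-\mu_j})
\end{equation}
for such $\theta$, and also $C\ge\max\mu_j$.

Fix $m\ge1$. We use $m$ elements $N_1,\dots,N_m$ of $\mathcal N$, and attach the index $i$ to the objects and variables belonging to $N_i$. The tuple $(N_1,\dots,N_m)$ runs through a sequence along which
\begin{equation}\label{separated}
v_1\to\infty\,,\qquad v_{i+1}/w_i\to\infty\quad(1\le i<m)\,,
\end{equation}
and the symbols $O$, $o$ and $\gg$ refer to this sequence.

The variables $z_i$ and $u_i=z_i-1$ get the weight $v_i$, and every other variable with index $i$ gets the weight $w_i$. The order of a power series is the least weight of its monomials. The size of a polynomial is the sum over all variables of the weight times the partial degree.

For a non-zero polynomial $g$ over $K$, let $h(g)$ be the height of the polynomial obtained by replacing each $z_i$ by $R_iz_i$. We compute it with Gauss norms at the finite places and Mahler measures at the infinite places. Then $h(g)\ge0$ and $h(g_1g_2)=h(g_1)+h(g_2)$. Moreover $h(g)$ differs from the projective height of the scaled coefficient vector by at most a constant times the sum of the partial degrees \cite[Section 1.6]{BG}. That sum is $o(\sz g)$, so we may pass freely between the two heights.

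Apply Lemma \ref{chart}(iii) $m$ times to get $\tau_i^0$ and $s_i(u)$. At the $i$th step let $F$ contain the coordinates of $\tau_j^0$ and the Taylor coefficients of $s_j$ for all $j<i$. Consider polynomials $g$ over $K$ in the variables
\begin{equation}\label{variables}
z_1,\ \sigma_1,\ \tau_1,\ Y_1,\ \dots,\ z_m,\ \sigma_m,\ \tau_m,\ Y_m\,,
\end{equation}
where $\sigma_i$ and $\tau_i$ are $r$-tuples and $Y_i$ is a $k$-tuple. Let $\hat g$ be obtained by substituting $z_i=1+u_i$ and $\sigma_i=s_i(u_i)$, and expanding in the local coordinates $u_i$, $\tau_i-\tau_i^0$ and $Y_i-\bar y_i$. The map $g\mapsto\hat g$ is injective, even on polynomials over $\C$. We put $\ord g=\ord\hat g$.

Call a sequence of non-zero polynomials $g$, defined along some subsequence, \emph{bad} if
\[
\ord g>0\,,\qquad\sz g=O(\ord g)\,,\qquad h(g)=o(\ord g)\,.
\]
The following is our form of Roth's lemma.

\begin{lemma}\label{roth}
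There is no bad sequence.
\end{lemma}

\begin{proof}
Suppose there is one. Choose it so that the last variable $S$ that it involves, in the list \eqref{variables}, comes as early as possible. We pass to subsequences without comment.

Choose $\lambda\to\infty$ with $\sz g+\lambda h(g)=O(\ord g)$. Order, size and height are non-negative and additive on products. So some irreducible factor of $g$ satisfies the same inequality, and these factors form a bad sequence. We may therefore assume that every $g$ is irreducible over $K$ and involves $S$. Put $H=\ord g$, let $i$ be the index of $S$, and let $\omega$ be its weight. Then $H\gg\sz g\ge\omega$.

\emph{Step 1: $S$ is not a coordinate of $\sigma_i$.} Otherwise write $g=\sum_\beta g_\beta\sigma_i^\beta$, where the $g_\beta$ involve only $z_i$ and earlier variables. The coefficients of the series $\hat g_\beta$ lie in a field over which $s_i(0)$ is algebraically independent. So the terms of least weight cannot cancel, and $\ord g=\min\ord g_\beta$. Any non-zero $g_\beta$ then gives a bad sequence without $S$, a contradiction.

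Thus $S$ is $z_i$ or a coordinate of $\tau_i$ or $Y_i$. In each case $S-S^0$ is a local coordinate for some number $S^0$, and the images of the other variables of $g$ do not depend on it.

\emph{Step 2: resultants.} Call a derivation $\Delta$ cheap if $\deg_S\Delta g\le\deg_Sg$ and either $\Delta g=0$ or
\[
\ord\Delta g\ge H/2\,,\qquad\sz\Delta g=O(H)\,,\qquad h(\Delta g)=o(H)\,.
\]
We claim that then $g$ divides $\Delta g$ from some point on. If not, put $b=\deg_Sg=O(H/\omega)$. Let $g^*$ be the $2b\times2b$ Sylvester determinant of $g$ and $\Delta g$, both regarded as polynomials of degree $b$ in $S$. Since $g$ is irreducible, $g^*\ne0$. Expanding the determinant gives $\sz g^*=O(bH)$ and $h(g^*)=o(bH)$.

The determinant is unchanged if we expand both polynomials in powers of $S-S^0$. The coefficient of $(S-S^0)^j$ has order at least $H/2-j\omega$, and the column numbered $j$ contains only coefficients with indices at most $j$. Hence
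\[
\ord g^*\ge\sum_{j=0}^{2b-1}\max\{0,H/2-j\omega\}\ge\frac H4\min\Bigl\{2b,\frac{H}{4\omega}\Bigr\}\gg bH\,.
\]
So $g^*$ is a bad sequence without $S$, and the claim follows.

If $H/\omega\to\infty$, then $\partial/\partial S$ is cheap, although $g$ does not divide $\partial g/\partial S$. Therefore $H\asymp\omega$, and in particular $h(g)=o(\omega)$.

\emph{Step 3: conclusion.} The partial derivatives in the coordinates of $\tau_j$ and $Y_j$ with $j<i$ are cheap, since they lower the order by at most $w_j=o(H)$. Let $Q$ be a common denominator of $\Theta$ with $Q(1,0)\ne0$, and put
\[
\Delta_j=Q(z_j,\sigma_j)\Bigl(\frac{\partial}{\partial z_j}+\Theta(z_j,\sigma_j)\cdot\frac{\partial}{\partial\sigma_j}\Bigr)\,.
\]
As $s_j(0)$ is generic, $Q(1,s_j(0))\ne0$. So $\Delta_j$ acts on $\hat g$ as a unit times $\partial/\partial u_j$. It lowers the order by at most $v_j$, and it raises the size by $O(w_j)$ and the height by $O(v_j)+o(H)$. Hence $\Delta_j$ is cheap for $j<i$, and also for $j=i$ when $\omega=w_i$.

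By Step 2, all iterated derivatives of $\hat g$ in the corresponding local coordinates are multiples of $\hat g$. They all vanish at the origin. So $\hat g$ vanishes identically when the remaining local coordinates are set equal to zero.

If $S=z_i$, this means that $g$ vanishes for $z_i=1$. Then $g$ is a constant multiple of $z_i-1$, and $h(g)$ is the height of $R_i$, which is $v_i=\omega$. This contradicts $h(g)=o(\omega)$.

In the other case $\omega=w_i$, and $g$ becomes the zero polynomial for $\tau_i=\tau_i^0$, $Y_i=\bar y_i$. Since $\tau_i^0$ is algebraically independent over $K$, it already does so for $Y_i=\bar y_i$. Regard $g$ as a polynomial with coefficients in $K[Y_i]$. A non-zero coefficient vanishes at $\bar y_i$, and has degree $O(H/w_i)=O(1)$ and height $o(w_i)$. This contradicts (D).
\end{proof}

From now on $H=w_m^2$. For a polynomial $P$ in the variables $z_i$, $\tau_i$ and the $(k+1)$-tuples $X^{(i)}$, $1\le i\le m$, define the power series
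\begin{equation}\label{series}
\mathcal P=P\Bigl(\bigl(1+u_i,\ \psi^{[\kappa_i]}(u_i)+\eta_i,\ X^{(i)}(\theta_i)\bigr)_{1\le i\le m}\Bigr)
\end{equation}
in the variables $u_i$, $\eta_i$ and $\theta_i$. Here $X^{(i)}(\theta_i)$ is the parametrization \eqref{param} for $N_i$.

\begin{lemma}\label{nonzero}
Let $P\ne0$ have coefficients in $K$ and degree less than $\delta$ in each $X^{(i)}_{k+1}$. If $\sz P=O(H)$ and $h(P)=o(H)$, then $\ord\mathcal P=o(H)$.
\end{lemma}

\begin{proof}
Each $\Pi_i$ is irreducible over $\Q$ and has a non-singular rational zero, so it is absolutely irreducible. Hence the quotient of the polynomial ring by $\Pi_1(X^{(1)}),\dots,\Pi_m(X^{(m)})$ is a domain, and $P$ is non-zero in it. This domain is free of rank $\delta^m$ over the ring of polynomials in the $z_i$, $\tau_i$ and $Y_i=\bar X^{(i)}$. The norm of $P$ down to that ring is non-zero, is a multiple of $P$ in the domain, and has size $O(H)$ and height $o(H)$.

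In the norm replace each $\tau_i$ by $\sigma_i*\tau_i$, and clear denominators by multiplying with powers, of exponent $O(H/w_i)$, of a fixed polynomial. The result $g$ is non-zero because $*$ is dominant. It has size $O(H)$ and height $o(H)$, so $\ord g=o(H)$ by Lemma \ref{roth}.

The series $\hat g$ is a multiple of the series obtained from $\mathcal P$ by substituting
\[
\eta_i=s_i(u_i)*\tau_i-\psi^{[\kappa_i]}(u_i)\,,\qquad\theta_i=(Y_i-\bar y_i)/J_i^2\,.
\]
These expressions have order at least $w_i$, because $s_i(u_i)*\tau_i^0=\psi(u_i)$ and $\kappa_iv_i\ge w_i$. Therefore $\ord\mathcal P\le\ord g$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Define $a>0$ by
\[
a^k=\frac{k+1}{k+2}\cdot\frac{\delta\mu_1\cdots\mu_k}{\varrho}\,.
\]
The claim is equivalent to $ka/(k+2)\le1$. Suppose that it fails, and fix $\varepsilon>0$ and $m$ with
\begin{equation}\label{choice}
\frac{ka}{k+2}>1+2\varepsilon\,,\qquad m\ge\frac{2[K:\Q]a^2}{\varepsilon^2}\,.
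\end{equation}

\emph{Step 1: a local expansion.} In Steps 1 and 2 we work with a single $N$ and an integer $D$, both tending to infinity, and with a fixed $\iota\in\operatorname{Gal}(K/\Q)$. By \eqref{dj},
\[
\mathcal R=\bigoplus_{j\ge0}\frac{z^j}{d_j}\,\mathcal O_K[\tau]
\]
is a ring. Define the length of a polynomial over $K$ by summing, over its monomials, $R^j$ times the largest absolute value of a conjugate of the coefficient, where $j$ is the exponent of $z$. Length is submultiplicative.

Fix $B_0\in\mathcal O_K[z,\tau]$ with $B_0(1,0)\ne0$ such that $B_0W^\iota$ has entries in $\mathcal O_K[z,\tau]$. Let $d^*\le e^{O(\kappa)}$ be a common denominator of the derivatives of $\f$ at $0$ of orders at most $\kappa$. Each $\phi_j$ is an entry of $\f^\iota$. Let $F_j$ be the corresponding entry of
\[
d^*B_0(z,\tau)\,W^\iota(z,\tau)\,(\f^\iota)^{[\kappa]}(z^\ell)\,.
\]
By \eqref{dj} we have $F_j\in\mathcal R$. Its degree is $O(1)$ in $\tau$ and $O(\kappa)$ in $z$. Since $R^\ell=O(\kappa)$, its length is at most $e^{O(\kappa)}=e^{o(w)}$.

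Introduce variables $U_1,\dots,U_{k+1}$ by $U_j=F_0X_j-F_j$, and write
\[
F_0^\delta\,\Pi(X)=\pi U_{k+1}^\varrho-\sum_{\alpha\ne(0,\dots,0,\varrho)}\pi_\alpha U^\alpha\,.
\]
Here $\pi$ and the $\pi_\alpha$ are homogeneous polynomials in $F_0,\dots,F_{k+1}$ of degree at most $\delta$, with integer coefficients bounded by $e^{o(w)}$. By (C), the polynomial defining $\pi$ does not vanish at $(\phi_j(1))_j$, while those defining $\pi_\alpha$ with $|\alpha|<\varrho$ do. Lemma \ref{chart}(ii) gives
\begin{equation}\label{low}
\pi_\alpha\equiv0\pmod{z^\kappa}\qquad\text{for }|\alpha|<\varrho\,.
\end{equation}

Call a monomial reduced if it is not divisible by $U_{k+1}^\varrho$. Let $\mathcal T$ be the $K[z,\tau]$-linear operator that multiplies each reduced monomial by $\pi$, and in each other monomial replaces one factor $U_{k+1}^\varrho$ by $\sum\pi_\alpha U^\alpha$. On $\Pi=0$ it acts as multiplication by $\pi$. Let $\mu_*=\min\mu_j$ and $I=\lceil2aD/\mu_*\rceil$. For $P\in K[z,\tau,X]$ of degree at most $D+\delta$ in $X$, write $F_0^{D+\delta}P$ as a polynomial in $z,\tau,U$ and put
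\[
\mathcal S_\iota P=\mathcal T^I(F_0^{D+\delta}P)\,.
\]
Then
\begin{equation}\label{identity}
\mathcal S_\iota P=\pi^IF_0^{D+\delta}P\qquad\text{when }\Pi(X)=0\text{ and }U_j=F_0X_j-F_j\,.
\end{equation}
The linear map $\mathcal S_\iota$ preserves the property of having coefficients in $\mathcal R$, and multiplies lengths by at most $e^{o(Dw)}$. It raises the degree in $z$ by $O(\kappa D)$ and the degree in $\tau$ by at most $C_1D$ for a constant $C_1$. The degree of $\mathcal S_\iota P$ in $U$ is $O(D)$.

Define the depth of $z^j\tau^\lambda U^\alpha$ to be $jv+w\sum\mu_l\alpha_l$. We claim that every non-reduced monomial of $\mathcal S_\iota P$ has depth at least $aDw$. Such a monomial arises from a replacement in each of the $I$ rounds. By \eqref{low}, each replacement increases
\[
(\varrho+1)j/\kappa+2(\alpha_1+\dots+\alpha_k)+\alpha_{k+1}
\]
by at least $1$. By \eqref{scales} the depth is at least $\mu_*w/2$ times this quantity, and the claim follows.

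\emph{Step 2: counting.} Let $L$ be a large fixed integer, and let $V$ be the $K$-space with basis
\begin{equation}\label{basis}
\frac{z^j}{d_j}\,\tau^\lambda X^\beta\,,\qquad jv\le\frac{aDw}{k+2}\,,\quad\max_l\lambda_l<LD\,,\quad\beta_1+\dots+\beta_k\le D\,,\quad\beta_{k+1}<\delta\,.
\end{equation}
Then
\[
\dim V\sim\delta\,(LD)^r\,\frac{Dw}{v}\cdot\frac{aD^k}{(k+2)\,k!}\,.
\]
For $0\le x\le a$, let $V_x$ consist of the $P\in V$ for which $\mathcal S_\iota P$ has no monomial of depth less than $xDw$. All monomials to be excluded are reduced. Their number is at most
\[
\varrho\,((L+C_1)D)^r\,\frac{Dw}{v}\cdot\frac{(x+o(1))^{k+1}D^k}{(k+1)!\,\mu_1\cdots\mu_k}\,,
\]
uniformly in $x$. By the definition of $a$,
\[
\frac{\operatorname{codim}V_x}{\dim V}\le\Bigl(1+\frac{C_1}{L}\Bigr)^r\Bigl(\frac xa\Bigr)^{k+1}+o(1)\,.
\]
Choose a basis of $V$ that contains a basis of every $V_x$. Give each of its elements a score, namely the largest $x\in[0,a]$ for which it lies in $V_x$. If $L$ is large enough, the mean score is eventually
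\begin{equation}\label{mean}
a-\int_0^a\frac{\operatorname{codim}V_x}{\dim V}\,dx\ge\frac{k+1}{k+2}\,a-\varepsilon\,.
\end{equation}

\emph{Step 3: the auxiliary polynomial.} Take $N_1,\dots,N_m$ as in \eqref{separated} and put $D_i=\lceil H/w_i\rceil$. Then $D_i\to\infty$ and $H\le D_iw_i\le(1+o(1))H$. Let $\mathcal V$ be the tensor product of the $m$ spaces $V$, and let $\mathcal S_\iota$ now denote the tensor product of the $m$ maps. Depths add over the $m$ groups of variables. Put
\[
\Omega=mH\Bigl(\frac{k+1}{k+2}\,a-2\varepsilon\Bigr)\,.
\]
The products of the basis elements chosen in Step 2 form a basis of $\mathcal V$. By \eqref{mean} and Chebyshev's inequality, the proportion of them with total score less than $\Omega/H$ is at most $a^2/(m\varepsilon^2)$. By \eqref{choice}, the condition
\begin{equation}\label{condition}
\text{for every $\iota$, all monomials of $\mathcal S_\iota(P^\iota)$ have depth at least $\Omega$}
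\end{equation}
therefore defines a $K$-subspace of $\mathcal V$ of codimension at most $\frac12\dim\mathcal V$.

Express $P$ in the products of the elements \eqref{basis}. These products have rational coefficients and length at most $e^{o(H)}$. After applying $\iota^{-1}$, the condition \eqref{condition} becomes a system of linear equations over $\mathcal O_K$, and all conjugates of their coefficients are at most $e^{o(H)}$. Also $\log\dim\mathcal V=o(H)$. We apply Siegel's lemma \cite[Chapter I]{Lang} to a maximal independent subsystem. It gives $P\ne0$ satisfying \eqref{condition}, whose coordinates lie in $\mathcal O_K$ and have all conjugates at most $e^{o(H)}$.

The numbers $R^j/d_j$ are algebraic integers whose conjugates are at most $4^\kappa$. Hence $h(P)=o(H)$. Clearly $\sz P=O(H)$. By Lemma \ref{nonzero}, some monomial of weight $o(H)$ has a non-zero coefficient $\Xi\in K$ in the series \eqref{series}.

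\emph{Step 4: the denominator of $\Xi$.} By \eqref{basis}, the coefficients of $P$ have a common denominator at most $\prod_i\exp(aD_iw_i/(k+2))$. By \eqref{param}, the substitution for $X^{(i)}$ contributes a factor $N_i^{D_i+\delta}$. Let $j_i$ be the exponent of $u_i$ in our monomial. By \eqref{hurwitz} and \eqref{dj}, the substitution for $\tau_i$ contributes a factor at most $C_0^{\,j_i}R_i^{\ell j_i}=e^{o(H)}$. So $\Xi$ has a denominator at most
\begin{equation}\label{den}
\exp\Bigl(mH\Bigl(1+\frac{a}{k+2}\Bigr)+o(H)\Bigr)\,.
\end{equation}

\emph{Step 5: the conjugates of $\Xi$.} The series $X^{(i)}(\theta_i)$ have rational coefficients. So $\Xi^\iota$ is the same coefficient of the series $\mathcal P^\iota$ formed with $P^\iota$, $\psi^\iota$ and the unchanged $X^{(i)}(\theta_i)$. We estimate $\mathcal P^\iota$ on the polydisc
\[
|u_i|\le e^{-v_i}\,,\qquad|\eta_i|\le e^{-2Cw_i}\,,\qquad|\theta_i|\le e^{-2Cw_i}\,.
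\]
Drop the index $i$ for a moment. Since $\kappa v/w\to\infty$, the errors made by truncating $\psi^\iota$ and $\f^\iota$ are smaller there than any fixed power of $1/N$. Lemma \ref{chart}(i) gives
\[
F_j=d^*B_0\cdot\bigl(\phi_j(1)+O(N^{-C})\bigr)\,,\qquad|d^*B_0|=e^{o(w)}\,.
\]
Together with \eqref{param} this yields $|U_j|\le N^{-\mu_j+o(1)}$ and $|F_0|=e^{o(w)}$. By (C) and Theorem \ref{liouville} it also yields $|\pi|\ge e^{-o(w)}$.

The polynomial $\mathcal S_\iota(P^\iota)$ has length at most $e^{o(H)}$. So the coefficient of a monomial containing $\prod z_i^{j_i}$ is at most $e^{o(H)-\sum j_iv_i}$. Its degree in the $z_i$ and $\tau_i$ is $o(H)$, and these variables are bounded on the polydisc. By \eqref{condition} its value there is at most $e^{-\Omega+o(H)}$. By \eqref{identity} the same bound holds for $\mathcal P^\iota$. Our monomial has weight $o(H)$, so Cauchy's inequality gives
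\[
|\Xi^\iota|\le e^{-\Omega+o(H)}\qquad\text{for every }\iota\,.
\]
Multiplying $\Xi$ by its denominator and using \eqref{den}, we get a non-zero algebraic integer whose conjugates are all at most
\[
\exp\Bigl(mH\Bigl(1+2\varepsilon-\frac{ka}{k+2}+o(1)\Bigr)\Bigr)\,.
\]
By \eqref{choice} this tends to $0$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let $\mu>0$, and suppose that for infinitely many $N$ there is $x\in N^{-1}\Z^n$ with $|x_j-\xi_j|\le N^{-\mu}$ for all $j$. We show that $\mu\le\mu(n,k)$ for some $k$ with $k_0\le k\le n$.

Fix a non-principal ultrafilter $\mathcal U$ on the set of these $N$. Let $\mathbb K$ be the corresponding ultrapower of $\C$, an algebraically closed field. Let $\mathcal F\subset\mathbb K$ be the subfield of classes of rational sequences whose height is $o(w)$ along $\mathcal U$. The sequence $x$ is a point of $\mathbb K^n$. Let $Z\subset\mathbb P^n$ be the Zariski closure of $(1:x)$ over $\mathcal F$, of dimension $k$ and degree $\delta$.

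A polynomial over $\mathcal F$ vanishing at $x$ is represented, up to a scalar, by integer polynomials $g$ of bounded degree with coefficients at most $e^{o(w)}$. These satisfy $|g(\xi)|\le N^{-\mu+o(1)}$, so $g(\xi)=0$ by Theorem \ref{liouville}. Thus $(1:\xi)\in Z$. Linear or algebraic independence of fixed numbers over $\Q$ implies the same over $\mathcal F$, so $k\ge\operatorname{trdeg}\Q(\xi)$. If $k=0$, the $x_j$ are rational roots of polynomials of height $o(w)$ and so lie in $\mathcal F$. Then $\xi=x$, which is impossible. Hence $k_0\le k\le n$.

Let $\mathcal C(A_1,\dots,A_{k+1})$ be the Chow form of $Z$ \cite[Chapter X]{HP}. Its arguments are linear forms on $\mathbb K^{n+1}$, and it vanishes when they have a common zero on $Z$. It has coefficients in $\mathcal F$ and is a form of degree $\delta$ in the maximal minors of the coefficient matrix of the $A_i$. For $b\in\mathbb K^{n+1}\setminus\{0\}$, let $\varrho(b)$ be the largest $\varrho$ such that $\mathcal C$ lies in the $\varrho$th power of the ideal generated by $A_1(b),\dots,A_{k+1}(b)$. Put $\varrho=\varrho(1,\xi)\ge1$.

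The set of $b$ with $\varrho(b)\ge\varrho$ is stable under the automorphisms of $\mathbb K$ over $\mathcal F$. Its linear span is therefore defined over $\mathcal F$. The span contains $(1,\xi)$, so it is all of $\mathbb K^{n+1}$. Choose a basis $b_0,\dots,b_n$ from the set and use the $A_i(b_j)$ as coordinates. For each $j$, every monomial of $\mathcal C$ has degree at least $\varrho$ in $A_1(b_j),\dots,A_{k+1}(b_j)$. As $\mathcal C$ has total degree $(k+1)\delta$, we get
\begin{equation}\label{chow}
(n+1)\varrho\le(k+1)\delta\,.
\end{equation}

Let $l=(l_1,\dots,l_{k+1})$ be linear forms in the $n$ affine coordinates with integer coefficients, and let $x_0$ be the remaining homogeneous coordinate. Put
\[
y=l(x)\,,\qquad\zeta=l(\xi)\,,\qquad\Pi(X)=\mathcal C(l_1-X_1x_0,\dots,l_{k+1}-X_{k+1}x_0)\,.
\]
Then $\Pi\in\mathcal F[X]$ has degree at most $\delta$, and $\Pi(y)=0$. The $i$th argument of $\mathcal C$ takes the value $\zeta_i-X_i$ at $(1,\xi)$. So $\Pi(\zeta+U)$ has no terms of degree less than $\varrho$, and its part of degree $\varrho$ is a non-zero polynomial in $(l,U)$. That polynomial is invariant when $\mathrm{SL}_{k+1}$ acts on $l$ and $U$ together. Hence it is not identically zero for $U=(0,\dots,0,1)$, and (C) holds for $l$ outside a proper Zariski closed set.

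Outside another such set, $\bar y$ is a transcendence basis of $\mathcal F(x)$ over $\mathcal F$, the extension $\mathcal F(x)/\mathcal F(\bar y)$ has degree $\delta$, and $y_{k+1}$ is a primitive element. Integer points are Zariski dense, so we can fix $l$ avoiding both sets. Comparing degrees shows that $\Pi$ is a constant multiple of the minimal polynomial of $y_{k+1}$. So $\Pi$ is irreducible over $\mathcal F$, contains $X_{k+1}^\delta$, and satisfies $\partial_{k+1}\Pi(y)\ne0$.

Represent $\Pi$, up to a scalar, by primitive integer polynomials. The algebraic conditions in (B) and (C) then hold on a set in $\mathcal U$. So does irreducibility over $\Q$, since factors would have height $o(w)$ and would give a factorization over $\mathcal F$. The height of $\Pi$ divided by $w$ has limit $0$ along $\mathcal U$. For each $j\ge1$, consider the least height of a non-zero polynomial over $\Q$ of degree at most $j$ vanishing at $\bar y$. Divided by $w$, it has a positive limit along $\mathcal U$, because $\bar y$ is algebraically independent over $\mathcal F$.

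A diagonal choice gives an infinite set $\mathcal N$ on which all these limits are ordinary limits. On it (A)--(D) hold with every $\mu_j=\mu$. Proposition \ref{main} and \eqref{chow} give
\[
\mu^k\le c_k\,\frac{k+1}{n+1}=\mu(n,k)^k\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{product}]
Write $\|N\xi_j\|=|N\xi_j-M_j|=N^{-\lambda_j}$, and suppose that $\sum\lambda_j\ge c_n-1+\varepsilon$ infinitely often. Along a subsequence each $\lambda_j$ has a limit $\lambda_j^*\in[0,\infty]$, and $\prod(1+\lambda_j^*)\ge1+\sum\lambda_j^*>c_n$. Choose $0<\mu_j<1+\lambda_j^*$ with $\mu_1\cdots\mu_n>c_n$.

Take $k=n$, $\delta=\varrho=\mu_{n+1}=1$, $\Pi=X_{n+1}$, $\zeta=(\xi,0)$ and $y=(M_1/N,\dots,M_n/N,0)$. Conditions (A)--(C) are clear. By Theorem \ref{liouville}, a polynomial violating (D) would eventually vanish at $\xi$, so (D) holds as well. This contradicts Proposition \ref{main}.

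Finally, with $x=1/(k+1)$ we have
\begin{equation}\label{expansion}
(k+1)\log\Bigl(1+\frac2k\Bigr)=2+\frac{2x^2}{3}+\frac{2x^4}{5}+\cdots<2+x\,.
\end{equation}
Since $c_k=(1-x)(1+2/k)^{k+1}$, it follows that $c_k<e^2<7.39$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{simple}]
The inequality $\mu(n,k)\le1+4/n$ is equivalent to
\[
k(1+2/k)^{k+1}\le(n+1)(1+4/n)^k\,.
\]
For $k=1$ it reads $9\le n+5+4/n$, which is true. Let $k\ge2$. By \eqref{expansion} the sequence $(1+2/k)^{k+1}$ decreases, so the left side is at most $8k$. The right side is at least
\[
\min_{x>0}x(1+4/x)^k=4k\Bigl(1+\frac1{k-1}\Bigr)^{k-1}\ge8k\,.
\]
This proves the first bound. Applied to all subsets with $j$ elements, it shows that the $j$th smallest of the numbers $\|N\xi_i\|$ eventually exceeds $N^{-4/j-\varepsilon/n}$. Multiplying over $j$ gives the second bound.

For the last claim put $x=(k+2)/(n+1)$. Then $k\log\mu(n,k)\le2+\log x\le ex$. If $x\le e^{-2}$, then $\mu(n,k)\le1$. Otherwise $k\gg n$ and $\log\mu(n,k)\le e/n+O(1/n^2)$.
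\end{proof}

\begin{proof}[Proof of Corollary \ref{exp}]
By the Lindemann--Weierstrass theorem the numbers $1,e^{\alpha_1},\dots,e^{\alpha_n}$ are linearly independent over $\Q$, and the $e^{\alpha_j}$ are algebraically independent when the $\alpha_j$ are linearly independent over $\Q$. Apply Corollary \ref{simple} and Theorem \ref{product}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AF} B. Adamczewski and C. Faverjon, The Siegel--Shidlovskii method revisited, arXiv:2611.02907.
\bibitem{Andre} Y. Andr\'e, S\'eries Gevrey de type arithm\'etique I, Ann. of Math. 151 (2000), 705--740.
\bibitem{Baker} A. Baker, On some Diophantine inequalities involving the exponential function, Canad. J. Math. 17 (1965), 616--626.
\bibitem{Beukers} F. Beukers, A refined version of the Siegel--Shidlovskii theorem, Ann. of Math. 163 (2006), 369--379.
\bibitem{BG} E. Bombieri and W. Gubler, Heights in Diophantine Geometry, Cambridge University Press, 2006.
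\bibitem{Borel} A. Borel, Linear Algebraic Groups, 2nd ed., Springer, 1991.
\bibitem{Chud} G. V. Chudnovsky, On some applications of diophantine approximations, Proc. Nat. Acad. Sci. USA 81 (1984), 1926--1930.
\bibitem{EF} J.-H. Evertse and R. G. Ferretti, Diophantine inequalities on projective varieties, Int. Math. Res. Not. 2002, 1295--1330.
\bibitem{FW} G. Faltings and G. W\"ustholz, Diophantine approximations on projective spaces, Invent. Math. 116 (1994), 109--138.
\bibitem{FR1} S. Fischler and T. Rivoal, Values of $E$-functions are not Liouville numbers, J. \'Ec. polytech. Math. 11 (2024), 1--18.
\bibitem{FR2} S. Fischler and T. Rivoal, Rational approximations to values of $E$-functions, arXiv:2312.12043.
\bibitem{FR3} S. Fischler and T. Rivoal, A new transcendence measure for the values of the exponential function at algebraic arguments, arXiv:2502.17992.
\bibitem{HP} W. V. D. Hodge and D. Pedoe, Methods of Algebraic Geometry II, Cambridge University Press, 1952.
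\bibitem{Kappe} L.-C. Kappe, Zur Approximation von $e^\alpha$, Ann. Univ. Sci. Budapest. E\"otv\"os Sect. Math. 9 (1966), 3--14.
\bibitem{Lang} S. Lang, Introduction to Transcendental Numbers, Addison-Wesley, 1966.
\bibitem{LMT} K. Lepp\"al\"a, T. Matala-aho and T. T\"orm\"a, Rational approximations of the exponential function at rational points, arXiv:1609.07076.
\bibitem{MR} D. McKinnon and M. Roth, Seshadri constants, diophantine approximation, and Roth's theorem for arbitrary varieties, Invent. Math. 200 (2015), 513--583.
\bibitem{OpenAI} OpenAI, The irrationality exponent of $\pi$ is $2$, preprint, 2026.
\bibitem{PS} M. van der Put and M. F. Singer, Galois Theory of Linear Differential Equations, Springer, 2003.
\bibitem{Roth} K. F. Roth, Rational approximations to algebraic numbers, Mathematika 2 (1955), 1--20.
\bibitem{Schmidt} W. M. Schmidt, Simultaneous approximation to algebraic numbers by rationals, Acta Math. 125 (1970), 189--201.
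\bibitem{Shid} A. B. Shidlovskii, Transcendental Numbers, de Gruyter, 1989.
\bibitem{Vojta} P. Vojta, Roth's theorem with moving targets, Amer. J. Math. 118 (1996), 691--700.
\bibitem{Zud} W. Zudilin, On rational approximations of values of a certain class of entire functions, Sb. Math. 186 (1995), 555--590.
\end{thebibliography}

\end{document}
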